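\documentclass[11pt]{amsart}
\usepackage{amssymb,stmaryrd,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\imp}{\rightarrow}
\newcommand{\sem}[1]{\llbracket #1\rrbracket}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\inj}{\mathsf{in}}
\newcommand{\case}{\mathsf{case}}
\newcommand{\Can}{\mathrm{Can}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Counting proofs and type isomorphisms for first-order logic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{type isomorphisms; first-order logic; existential quantification; sums; finite models; cancellation; decidability}

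\begin{abstract}
We determine the type isomorphisms of first-order minimal logic with all its connectives, including existential quantification and disjunction. Two formulas are isomorphic if and only if they have the same number of proofs in every finite model. In particular, isomorphism is decidable.

The proof rests on a cancellation theorem for a category of stratified proofs with finite hom-sets. It also gives an axiomatization by the standard laws and one cancellation rule.
\end{abstract}

\maketitle

\section*{Introduction}

Two formulas are isomorphic when proofs can be converted from one to the other and back without loss. For the negative connectives this relation is well understood. A few equations axiomatize it for $\top$, $\wedge$ and $\imp$~\cite{Sol83,BDL92}. Laurent~\cite{Lau10} extended the axiomatization to $\forall$, in classical logic, by means of a game model in which every isomorphism comes from an isomorphism of labelled forests.

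With the positive connectives, isomorphisms are no longer rearrangements of a forest. Disjunction brings in the identities of Tarski's high school algebra problem, and no finite set of equations suffices~\cite{FDB06}. For formulas with $\exists$, normal forms are known~\cite{BI19}, but we know of no characterization or decision procedure.

\bigskip

Our goal is to solve the problem for the whole of first-order minimal logic. In a finite model, give each atomic fact a number of proofs. Read $\wedge$ and $\forall$ as products, $\vee$ and $\exists$ as sums, and $\imp$ as exponentiation. Every formula then has a number of proofs, and isomorphic formulas have the same number. Our main theorem (Theorem~\ref{thmmain}) is the converse:
\begin{quote}
\emph{Two first-order formulas with the same number of proofs in every finite model are isomorphic, by a pair of proofs which are inverse up to $\beta\eta$.}
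\end{quote}
Decidability follows. The result sits as follows among earlier ones:
\begin{center}
\begin{tabular}{|c||c|c|}
\hline
 & propositional & first-order\\
\hline
negative connectives & finite axiomatization~\cite{Sol83} & finite axiomatization~\cite{Lau10}\\
with $\vee$, $\exists$ & no finite axiomatization~\cite{FDB06} & Theorem~\ref{thmmain}\\
\hline
\end{tabular}
\end{center}

There are two difficulties. First, two counts can agree because of a polynomial factor with negative coefficients, which is the count of no formula. Second, under a block of quantifiers such a factor can be moved from some bound variables to others (Example~\ref{extwist}). The bodies of two isomorphic universal formulas then need not be isomorphic, in any order of the variables.

We deal with both by cancellation. After taking a power, which averages over the symmetries of the quantifier block, and multiplying by an auxiliary formula, the two sides can be compared by simpler isomorphisms. It remains to extract the root and to remove the auxiliary formula. We do this by counting morphisms. Hom-sets of proofs are infinite, so we first isolate a class of \emph{stratified} proofs whose hom-sets are finite.

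\bigskip

\noindent\emph{Related works.}
Counting in finite sets as a test for isomorphism goes back to Soloviev~\cite{Sol83}. For quantifier-free formulas with $\vee$, the question whether equal counts imply isomorphism is discussed in~\cite{FDB06,Ili14}, and Ilik~\cite{Ili14} settles a subclass. We assume no result on that case, and our concern is with the quantifiers. Our normal forms for formulas are a variant of those of Brock-Nannestad and Ilik~\cite{BI19}. For formulas built from $\exists$ and $\wedge$ alone, the theorem amounts to the known description of bag equivalence of conjunctive queries~\cite{CV93}.

The arithmetic of exponential expressions is due to Macintyre~\cite{Mac81} and Wilkie~\cite{Wil00}. Proposition~\ref{propwilkie} is in substance Wilkie's. Cancellation by counting homomorphisms is Lov\'asz's method~\cite{Lov67}. Canonical proofs obtained by performing all possible case analyses appear in~\cite{ADHS01,Sch17}, and the use of classes of terms to separate proofs recalls Friedman's argument~\cite{Fri75}.

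\section{Notations and languages}

\subsection{First-order minimal logic}

We fix a first-order language without equality. Formulas, taken up to renaming of bound variables, are given by
\[
A ::= \top \mid X\vec t \mid A\wedge A \mid A\vee A \mid A\imp A \mid \forall x A \mid \exists x A .
\]
The formulas $X\vec t$ are the \emph{atoms}. Falsity may be present as a relation symbol of arity $0$, with no rule of its own. We write $A^g$ for the conjunction of $g$ copies of $A$.

Proofs are Church style terms for natural deduction, with the usual typing rules. The constructs and the equations are in Table~\ref{tabeq}, where type annotations and freshness conditions are omitted. Two proofs with the same context and conclusion are \emph{$\beta\eta$-equal} if these equations identify them in that context. The permutative conversions for $\case$ are derivable. As in~\cite{Lau10}, a proof may contain free first-order variables.

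\begin{table}[ht]
\[
\begin{array}{c|l|l}
 & \beta & \eta\\ \hline
\top & & \star=M\\
\wedge & \pi_i\pair{M_1}{M_2}=M_i & \pair{\pi_1M}{\pi_2M}=M\\
\imp & (\lambda a.M)N=M[N/a] & \lambda a.(M)a=M\\
\forall & (\Lambda x.M)\{t\}=M[t/x] & \Lambda x.M\{x\}=M\\
\vee & \case(\inj_iM;a.N_1,a.N_2) & \case(M;a.L[\inj_1a/c],a.L[\inj_2a/c])\\
 & \qquad=N_i[M/a] & \qquad=L[M/c]\\
\exists & \case([t,M];xa.N) & \case(M;xa.L[[x,a]/c])\\
 & \qquad=N[t/x][M/a] & \qquad=L[M/c]
\end{array}
\]
\caption{Equality of proofs}\label{tabeq}
\end{table}

The formulas $A$ and $B$ are \emph{isomorphic}, written $A\cong B$, if there are proofs $a:A\vdash M:B$ and $b:B\vdash N:A$ such that $N[M/b]$ is $\beta\eta$-equal to $a$ and $M[N/a]$ is $\beta\eta$-equal to $b$. Isomorphism is a congruence, and it contains the standard laws of Table~\ref{tablaws}.

\begin{table}[ht]
\[
\begin{array}{rclrcl}
A\wedge(B\wedge C)&=&(A\wedge B)\wedge C & A\vee(B\vee C)&=&(A\vee B)\vee C\\
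A\wedge B&=&B\wedge A & A\vee B&=&B\vee A\\
A\wedge\top&=&A & A\wedge(B\vee C)&=&(A\wedge B)\vee(A\wedge C)\\
A\imp\top&=&\top & A\imp(B\wedge C)&=&(A\imp B)\wedge(A\imp C)\\
\forall x\top&=&\top & (A\wedge B)\imp C&=&A\imp(B\imp C)\\
\forall x(A\wedge B)&=&\forall xA\wedge\forall xB & \exists x(A\vee B)&=&\exists xA\vee\exists xB\\
F\imp\forall xA&=&\forall x(F\imp A) & F\wedge\exists xA&=&\exists x(F\wedge A)\\
\forall x\forall yA&=&\forall y\forall xA & \exists x\exists yA&=&\exists y\exists xA\\[1ex] \hline
\top\imp A&=&A & (A\vee B)\imp C&=&(A\imp C)\wedge(B\imp C)\\
(\exists xA)\imp F&=&\forall x(A\imp F)
\end{array}
\]
\caption{Standard laws ($x$ is not free in $F$)}\label{tablaws}
\end{table}

\subsection{Counting}

\begin{defi}[Finite model]
A \emph{finite model} consists of a non-empty finite set $D$, an interpretation of the function symbols and of the variables in $D$, and a \emph{weight} function $D^k\to\mathbb N$ for each relation symbol of arity $k$. It is \emph{positive} if no weight is $0$. The \emph{count} $|A|$ of an atom is its weight, $|\top|=1$, and
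\begin{gather*}
|A\wedge B|=|A|\,|B|,\qquad |A\vee B|=|A|+|B|,\qquad |A\imp B|=|B|^{|A|},\\
|\forall xA|=\prod_{d\in D}|A|_{x\mapsto d},\qquad |\exists xA|=\sum_{d\in D}|A|_{x\mapsto d},
\end{gather*}
with $0^0=1$. We write $A\doteq B$ if $|A|=|B|$ in every positive finite model.
\end{defi}

Interpret each atomic fact as a set whose size is its weight, and the connectives by products, disjoint unions and function spaces. This validates Table~\ref{tabeq}, and $A$ becomes a set with $|A|$ elements. Hence isomorphic formulas have the same count in every finite model. In a positive model all counts are positive.

\begin{exa}\label{extwist}
Write $p=Xx$, $q=Xy$ and $r=Zx$, and use arithmetical notation for $\top$, $\vee$ and $\wedge$. Consider
\begin{align*}
A&=\forall x\forall y\,\big((1+p^3)(1+q)+r(1+p^2+p^4)(1+q+q^2)\big),\\
B&=\forall x\forall y\,\big((1+p)(1+q^3)+r(1+p+p^2)(1+q^2+q^4)\big).
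\end{align*}
Let $E=(1+p)(1+q)+r(1+p+p^2)(1+q+q^2)$. The two bodies have counts $E\cdot(1-p+p^2)$ and $E\cdot(1-q+q^2)$. (The factorizations are those of Wilkie's identity~\cite{Wil00}.) The bodies are thus not isomorphic, even after exchanging $x$ and $y$ in one of them. But their products over all pairs $(x,y)$ agree, so $A\doteq B$. Our theorem will give $A\cong B$.
\end{exa}

\subsection{Normal forms for formulas}

We define sums, products and blocks by mutual induction.
\begin{itemize}
\item A \emph{sum} is a formula $\exists\vec y_1P_1\vee\dots\vee\exists\vec y_rP_r$, where $r\ge1$, the $P_i$ are products, and the lists $\vec y_i$ may be empty.
\item A \emph{product} is a conjunction of atoms and blocks. The empty product is $\top$.
\item A \emph{block} is a formula $\forall\vec z(H\imp S)$, where $H$ is a product, $S$ is a sum other than $\top$, and $\vec z$ and $H$ are not both empty. Its \emph{premise} is $(\vec z,H)$ and its \emph{conclusion} is $S$.
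\end{itemize}
A product is a particular sum. The \emph{depth} of a sum is the largest depth of its blocks, or $0$ if there is none. The depth of a block is one more than the larger of the depths of $H$ and $S$.

\begin{prop}[Normal forms]\label{propnf}
Up to Table~\ref{tablaws}, every formula is a sum. Up to the upper part of that table, the conjunction of two sums is a sum whose depth is the larger of their depths.
\end{prop}

\begin{proof}
For the second claim, distribute $\wedge$ over $\vee$ and $\exists$. The first is proved by induction on the formula. The cases of $\vee$, $\exists$ and $\wedge$ are now immediate. The formula $\forall zS$ becomes $\forall z(\top\imp S)$, which is a block or equals $\top$. The formula $(\bigvee_i\exists\vec y_iP_i)\imp S$ becomes $\bigwedge_i\forall\vec y_i(P_i\imp S)$, and each conjunct is a block or equals $\top$ or $S$.
\end{proof}

\section{A finitary category of proofs}

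\subsection{Stratified proofs}

The formula $X\imp X$ has infinitely many endomorphisms, because the result of a function can be used as its argument. So has $\forall x\exists y\top$, because a witness can be used to instantiate $x$. We forbid both kinds of feedback.

The \emph{order} of a formula is the nesting depth of its antecedents. It is $0$ for atoms and $\top$. The order of $B\imp A$ is $\max(\mathrm{ord}\,B+1,\mathrm{ord}\,A)$, and the other connectives take the maximum. The order of a sum is at most its depth. We reserve a first-order variable $o$, which is never bound.

\begin{defi}[Stratified proof]
An \emph{$n$-context} consists of
\begin{itemize}
\item \emph{hypotheses} $a:A$, with $A$ of order at most $n$;
\item \emph{inputs} $u:B$, with $B$ of order less than $n$;
\item a finite set of \emph{witness variables}, containing $o$, and a finite set of \emph{index variables}.
\end{itemize}
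Other first-order variables may occur in the formulas. The context is \emph{plain} if it has no input, no index variable, and no witness variable except $o$.

By induction on $n$, an \emph{$n$-proof} in an $n$-context is a proof from its hypotheses and inputs in which the argument $N$ of each outermost-level application $(M)N$ is a plain $(n-1)$-proof whose hypotheses are among the inputs in scope, and which obeys the following rules outside these arguments:
\begin{itemize}
\item all formulas have order at most $n$, and inputs do not occur;
\item $\lambda$ binds inputs, and $\Lambda$ binds index variables;
\item $\case$ binds hypotheses and witness variables;
\item in $M\{t\}$ the term $t$ is an index variable, and in $[t,M]$ it is a witness variable.
\end{itemize}
Here an application is outermost-level if it does not lie inside the argument of another one. An $n$-proof is \emph{plain} if its context is.
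\end{defi}

\begin{exa}
With the hypothesis $f:X\imp X$, the proof $\lambda u.(f)u$ is a plain $1$-proof and $\lambda u.(f)(f)u$ is not. For formulas of order at most $n$, the usual proofs of the laws in the upper part of Table~\ref{tablaws} are plain $n$-proofs. The last two laws of the lower part need a case analysis on an input. We use the lower part only to reach normal forms.
\end{exa}

The $n$-proofs are closed under substitution of $n$-proofs for hypotheses, of plain $(n-1)$-proofs for inputs, and of variables for variables of the same kind. They are therefore closed under $\beta$-reduction and permutative conversions. By the strong normalization theorem for natural deduction~\cite{Pra71}, every $n$-proof reduces, by steps outside the arguments, to an $n$-proof with no redex outside the arguments. We call such an $n$-proof \emph{normal}.

\subsection{Interpretation}\label{secinterp}

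We define an equivalence $\equiv_n$ on $n$-proofs by induction on $n$. For $B$ of order less than $n$, let $T(B)$ be the set of plain $(n-1)$-proofs of $B$, from arbitrary hypotheses, modulo $\equiv_{n-1}$. Fix a countably infinite set $\Omega$. To each formula of order at most $n$ we associate a non-empty set:
\begin{gather*}
\sem{X\vec t\,}=\Omega,\quad \sem{\top}=\{\star\},\quad \sem{A\wedge B}=\sem A\times\sem B,\quad \sem{A\vee B}=\sem A+\sem B,\\
\sem{B\imp A}=\sem A^{T(B)},\quad \sem{\forall xA}=\prod_y\sem{A[y/x]},\quad \sem{\exists xA}=\sum_y\sem{A[y/x]},
\end{gather*}
where $y$ ranges over all first-order variables.

An \emph{environment} $e$ consists of a map $\sigma$ from variables to variables which fixes $o$, an element $e(u)\in T(B\sigma)$ for each input $u:B$, and an element $e(a)\in\sem{A\sigma}$ for each hypothesis $a:A$. An $n$-proof $M$ of $A$ has a \emph{value} $\sem M_e\in\sem{A\sigma}$. It is given by the usual set-theoretic clauses, except that arguments are not evaluated:
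\[
\sem{(M)N}_e=\sem M_e\big(\text{class of }N\sigma[e(u)/u]_{u\text{ input}}\big).
\]
We write $M\equiv_nM'$ if $M$ and $M'$ have the same value in every environment. All the sets involved are non-empty, so this does not depend on the context in which the two proofs are typed.

An induction on $M$ shows that the value of a substitution instance of $M$ is the value of $M$ in the correspondingly modified environment. Thus $\equiv_n$ is compatible with substitution. The same fact for $n-1$ is what makes the displayed clause well defined. It also follows that values are preserved by $\beta$-reductions and permutative conversions outside the arguments, and by $\eta$-expansions.

\subsection{Canonical proofs}

A stratified proof can extract only finitely much information from its hypotheses. We describe this information by the questions and answers of Table~\ref{tabquestions}. In an answer, $b$ and $c$ are fresh hypotheses of the appropriate types and $y$ is a fresh witness variable.

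\begin{table}[ht]
\[
\begin{array}{l|l|l}
\text{hypothesis} & \text{questions} & \text{possible answers}\\ \hline
a:A\wedge B & \text{one} & a=\pair bc\\
a:A\vee B & \text{one} & a=\inj_1b\quad\text{or}\quad a=\inj_2b\\
a:\exists xA & \text{one} & a=[y,b]\\
a:\forall xA & \text{one for each index variable }z & a\{z\}=b\\
a:B\imp A & \text{one for each class in $T(B)$ of a} & (a)N=b\\
 & \text{proof $N$ from the inputs} &
\end{array}
\]
\caption{Questions and answers}\label{tabquestions}
\end{table}

\begin{defi}[Position]
A \emph{position} is an $n$-context together with a set of equations. It is obtained from an $n$-context without equations by finitely many steps of two kinds: adding a fresh input or index variable, and adding an answer to a question which has none yet. It is \emph{complete} if all its questions are answered.

An environment \emph{fits} the position $w$ if it satisfies its equations. For $n$-proofs in $w$, we write $M\sim_wM'$ if both of the following hold:
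\begin{itemize}
\item $M$ and $M'$ have the same value in every environment fitting $w$;
\item $M=M'$ is derivable in the context of $w$ from Table~\ref{tabeq} and the equations of $w$, the variables of $w$ being treated as constants.
\end{itemize}
\end{defi}

\begin{lem}[Generic environment]\label{lemgeneric}
Every position is fitted by an environment in which $\sigma$ is the identity and distinct atomic hypotheses have distinct values.
\end{lem}

\begin{proof}
Send each input to its own class, and choose distinct values for the atomic hypotheses. Treat the other hypotheses from the most recent to the oldest. The answers about $a$ prescribe either its value, or its values at finitely many distinct arguments, in terms of more recent hypotheses. Choose the rest arbitrarily.
\end{proof}

\begin{prop}[Canonical proofs]\label{propcan}
For each $n$, each position $w$ and each formula $A$ of order at most $n$, there is a finite set $\Can(w,A)$ of $n$-proofs of $A$ in $w$ such that:
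\begin{enumerate}
\item every $n$-proof of $A$ in $w$ is $\sim_w$-equivalent to a member of $\Can(w,A)$;
\item two distinct members have different values in some environment fitting $w$.
\end{enumerate}
In particular, in a given $n$-context, the $n$-proofs of $A$ fall into finitely many classes for $\equiv_n$, and $\equiv_n$ implies $\beta\eta$-equality.
\end{prop}

\begin{proof}
The last sentence is the case of a position without equations. We argue by induction on $n$. So each hypothesis has finitely many questions, and two arguments in the same class are $\beta\eta$-equal.

\emph{Reduction to complete positions.} Starting from $w$, answer open questions in some fixed order, branching at disjunctions. No input or index variable is added, and new hypotheses have smaller types than those they come from. We thus get a finite tree whose leaves are complete positions $w_1,\dots,w_k$.

Given $n$-proofs $M_j$ of $A$ in $w_j$, this tree assembles them into an $n$-proof $\mathsf T(M_1,\dots,M_k)$ in $w$. It uses $\case$ for $\vee$ and $\exists$, and otherwise substitutes $\pi_ia$, $a\{z\}$ or $(a)N$ for the new hypotheses. The equations of $w_j$ give
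\[
\mathsf T(M_1,\dots,M_k)\sim_{w_j}M_j .
\]
Moreover, two proofs in $w$ which are $\sim_{w_j}$-equivalent for all $j$ are $\sim_w$-equivalent. For values, this holds because an environment fitting $w$ extends to one fitting some $w_j$. For derivability it is Lemma~\ref{lemcases}, applied from the leaves to the root. So if the proposition holds for $A$ in the positions $w_j$, it holds in $w$ with
\[
\Can(w,A)=\{\mathsf T(M_1,\dots,M_k)\mid M_j\in\Can(w_j,A)\}.
\]

\emph{Complete positions.} Let $w$ be complete. We define $\Can(w,A)$ by induction on the number of connectives of $A$. Its members are:
\begin{itemize}
\item for an atom, the hypotheses of that type, and for $\top$, the proof $\star$;
\item for $A_1\wedge A_2$, the $\pair{M_1}{M_2}$ with $M_i\in\Can(w,A_i)$;
\item for $A_1\vee A_2$, the $\inj_iM$ with $M\in\Can(w,A_i)$;
\item for $\exists xA'$, the $[y,M]$ with $y$ a witness variable and $M\in\Can(w,A'[y/x])$;
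\item for $B\imp A'$, the $\lambda u.M$ with $M\in\Can(w+u,A')$, for a fresh input $u:B$;
\item for $\forall zA'$, the $\Lambda z.M$ with $M\in\Can(w+z,A')$, for a fresh index variable $z$.
\end{itemize}

Property (2) follows by the same induction. Lemma~\ref{lemgeneric} separates distinct hypotheses, distinct injections and distinct witnesses. If two bodies of abstractions differ in an environment $e$, the abstractions differ at the argument $e(u)$ or $\sigma(z)$.

For (1), we may assume that the given proof $M$ is normal. Call \emph{neutral} a hypothesis followed by projections, applications and instantiations. As $w$ is complete, a neutral proof is $\sim_w$-equivalent to a hypothesis, by induction on its length. Now a normal proof is neutral, or an introduction, or a $\case$ on a neutral proof. In the last situation the neutral proof is equivalent to a hypothesis, whose answer selects a branch. That branch, with its bound variables renamed, is a smaller normal proof in $w$.

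Hence $M$ is equivalent to a hypothesis or to an introduction. A hypothesis of non-atomic type is itself equivalent to an introduction, by its answer or by $\eta$. We conclude by applying the induction hypothesis on $A$ to the immediate subproofs.
\end{proof}

\begin{defi}[The category $\K_n$]
The objects of $\K_n$ are the formulas of order at most $n$. Its morphisms are the plain $n$-proofs $a:A\vdash M:B$ modulo $\equiv_n$, composed by substitution.
\end{defi}

The category $\K_n$ has finite products, given by $\top$ and $\wedge$. By Proposition~\ref{propcan}, its hom-sets are finite, and formulas isomorphic in $\K_n$ satisfy $A\cong B$.

\subsection{Cancellation}

Lov\'asz's argument cancels a factor only if there are enough morphisms into it. The factor we need to cancel may have no proof at all. We therefore pad all formulas so that they become provable, and keep track of the padding.

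An element of $\sem A$ can be seen as a tree, some of whose leaves are labelled in $\Omega$. We may replace $\Omega$ by another set while keeping the sets $T(B)$. A map between label sets then acts by relabelling. The values of $n$-proofs commute with relabelling, by induction on the proof.

For $k\in\{1,2\}$, let $A_k$ be obtained from $A$ by replacing each atom $R$ which is not inside an antecedent by $R\vee\top$ (if $k=1$) or by $R\vee\top\vee\top$ (if $k=2$). Then $\sem{A_k}$ is $\sem A$ with labels in $\Omega+k$. We call the new labels \emph{blanks}.

The same replacement turns $n$-proofs into $n$-proofs. It preserves $\equiv_n$, since $\Omega+k$ is in bijection with $\Omega$. So $A\mapsto A_k$ is a product-preserving functor on $\K_n$. By $\eta$-expansion, relabelling defines natural transformations
\[
\iota:A\to A_1,\qquad j_1,j_2:A_1\to A_2,\qquad \rho:A_2\to A_1 .
\]
Here $\iota$ is the inclusion, $j_1$ and $j_2$ send the blank to the first and to the second blank, and $\rho$ identifies the two blanks. The map $\iota$ is a monomorphism and $\rho j_1=\rho j_2=\mathrm{id}$. Finally there is a morphism $\top\to A_1$, built from blanks and the witness $o$.

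\begin{lem}[Removing the padding]\label{lempad}
A morphism $B\to A_1$ none of whose values contains a blank factors through $\iota$.
\end{lem}

\begin{proof}
Represent it by a canonical proof $M$. Consider a canonical subproof of type $R\vee\top$ which stands for an atom of $A$, in a complete position $w$. Some environment fits $w$, by Lemma~\ref{lemgeneric}. The value of the subproof in this environment is a leaf of a value of $M$, so it is not a blank. The subproof is thus of the form $\inj_1a$. Replacing all these subproofs by $a$ gives the required $n$-proof of $A$.
\end{proof}

\begin{thm}[Cancellation]\label{thmcancel}
Let $g\ge1$. If $A^g\wedge C$ and $B^g\wedge C$ are isomorphic in $\K_n$, so are $A$ and $B$.
\end{thm}

\begin{proof}
Let $\mathcal D$ be the full subcategory of $\K_n$ on $A$ and $B$. It is finite. For a formula $F$, let $\widehat F$ be the finite presheaf $\K_n(-,F)$ on $\mathcal D$. Fix a finite presheaf $Z$ on $\mathcal D$, and let $h(F)$ be the finite set of natural transformations $Z\to\widehat F$. Then $h$ is a product-preserving functor.

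For $x\in h(F_1)$, let $\varphi(x)\ge1$ be the number of $x'\in h(F_2)$ with $\rho x'=x$. For real $s$, put
\[
\zeta_F(s)=\sum_{x\in h(F_1)}\varphi(x)^{-s}.
\]
This is positive, since there is a morphism $\top\to F_1$. It is invariant under isomorphism in $\K_n$, and $\zeta_{F\wedge F'}=\zeta_F\zeta_{F'}$. The hypothesis gives $\zeta_A^g\zeta_C=\zeta_B^g\zeta_C$, hence $\zeta_A=\zeta_B$.

We claim that $\varphi(x)=1$ if and only if $x$ factors through $\iota$. If it does, no component of $x$ has a value with a blank. Such a value has only one preimage under $\rho$, so $\varphi(x)=1$. Conversely, if $\varphi(x)=1$ then $j_1x=j_2x$, so no component of $x$ has a value with a blank. By Lemma~\ref{lempad} each component factors through $\iota$. These factorizations are unique, and so form a natural transformation $Z\to\widehat F$.

The claim shows that $\zeta_F(s)$ tends to $\#h(F)$ as $s\to+\infty$. Therefore every finite presheaf $Z$ has as many maps to $\widehat A$ as to $\widehat B$.

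We finish as in~\cite{Lov67}. The number of maps $Z\to Y$ is the sum, over the congruences $\theta$ on $Z$, of the number of injective maps $Z/\theta\to Y$. By induction on its size, every $Z$ thus has as many injective maps to $\widehat A$ as to $\widehat B$. So each of these two finite presheaves embeds in the other, and they are isomorphic. By the Yoneda lemma, $A$ and $B$ are isomorphic in $\mathcal D$.
\end{proof}

\section{The arithmetic of formulas}

\subsection{Bases and powers}

We take a real variable $\xi_R$ for each atom $R$, and a real variable $\mu_x$ for each first-order variable $x$. They range over the positive reals. Let $\G_0$ be the set of these variables.

Suppose that $\G_k$ is an algebraically independent set of positive functions. A \emph{base} is an irreducible element of $\Z[\G_k]$ which takes only positive values and is not in $\G_k\setminus\G_0$. Prime numbers and variables are bases. A \emph{monomial} is a product of elements of $\G_k$, with coefficient $1$. A \emph{power} is a function $p^m$, where $p$ is a base and $m\ne1$ is a monomial. We obtain $\G_{k+1}$ by adding these powers to $\G_k$. The following result, proved in Appendix~\ref{appwilkie}, allows the construction to continue.

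\begin{prop}[Independence]\label{propwilkie}
At every stage, the variables and the powers, indexed by the pairs $(p,m)$, are algebraically independent over $\R$.
\end{prop}

Let $\G=\bigcup_k\G_k$, and let $s\in\Z[\G]$ take only positive values. Its irreducible factors never vanish, so they have constant sign. Hence $s$ can be written uniquely as $c\prod_pp^{\nu_p(s)}$, where $p$ ranges over the bases and $c$ is a product of powers. For a monomial $m\ne1$, the function
\begin{equation}\label{eqpower}
s^m=c^m\prod_p(p^m)^{\nu_p(s)}
\end{equation}
is then a product of powers. Indeed each factor $q^{m'}$ of $c$ gives the power $q^{m'm}$. Note that the exponent of this power is a proper multiple of $m$.

\subsection{Expansions}

Let $U$ be a non-empty finite set of first-order variables. The \emph{expansion} $A^U$ is a positive function of the real variables. It is $\xi_R$ for an atom $R$. It follows the clauses for counts on $\top$, $\wedge$, $\vee$ and $\imp$, and
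\[
(\exists xA)^U=\sum_{v\in U}\mu_v\,A[v/x]^U,\qquad (\forall xA)^U=\prod_{v\in U}\big(A[v/x]^U\big)^{\mu_v}.
\]
The set $U$ may contain free variables of $A$. For a tuple $\vec v$, we write $\mu_{\vec v}$ for the product of the $\mu_{v_i}$.

\begin{lem}[Counts and expansions]\label{lemexp}
If $A\doteq B$ then $A^U=B^U$ for every $U$. If $A^U=B^U$ for arbitrarily large $U$, then $A\doteq B$.
\end{lem}

\begin{proof}
We may let some of the $\mu_v$ tend to $0$, as long as one is left. All subexpressions then have positive limits, and the effect is to remove these $v$ from the range of the quantifiers.

For the second claim, take a positive model with domain $D$. Choose $U$ with at least $\#D$ variables which are free in neither formula. Identify $\#D$ of them with the elements of $D$, set their $\mu_v$ to $1$, and let the other $\mu_v$ tend to $0$. Give each $\xi_R$ the weight of $R$. We obtain $|A|=|B|$.

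For the first claim, let $D_0$ consist of $U$, of all the subterms of the atoms met in $A^U$ and $B^U$, and of one extra element. Interpret the symbols in $D_0$ so that each of these terms denotes itself. Choose positive integer weights for the relation symbols on $D_0$, and a positive integer $\mu_d$ for each $d\in D_0$. Replace each $d$ by $\mu_d$ copies, in such a way that functions and variables take first copies as values and weights do not depend on the copy.

The counts of $A$ and $B$ in this model are exponential expressions in the weights and the $\mu_d$. In them the quantifiers range over $D_0$ with multiplicities $\mu_d$. These expressions agree at all positive integers, so they agree at all positive reals. To see this, treat one variable at a time: an exp-log function which is analytic on $(0,\infty)$ and has arbitrarily large zeros is identically zero, by Hardy's theorem~\cite{Har10}. Letting $\mu_d$ tend to $0$ for $d\notin U$ gives $A^U=B^U$.
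\end{proof}

\begin{lem}[Shape of expansions]\label{lemshape}
If $P$ is a product, then $P^U$ is the product of the $\xi_R$ for the atoms $R$ among its conjuncts and of some powers. It differs from $1$ unless $P=\top$. If $S=\bigvee_i\exists\vec y_iP_i(\vec y_i)$ is a sum, then
\[
S^U=\sum_i\sum_{\vec v}\mu_{\vec v}\,P_i(\vec v)^U
\]
is a polynomial of $\Z[\G]$ with non-negative coefficients.
\end{lem}

\begin{proof}
When all the real variables equal $2$, every sum other than $\top$ has an expansion at least $2$, by induction. This gives the second assertion. The others follow by induction, since a block $\forall\vec z(H\imp S)$ expands to
\begin{equation}\label{eqblock}
\prod_{\vec v}\big(S(\vec v)^U\big)^{\mu_{\vec v}H(\vec v)^U}.
\end{equation}
Here the exponents are monomials other than $1$, so \eqref{eqpower} applies.
\end{proof}

\begin{lem}[Matching]\label{lemmatch}
Let $S$ and $T$ be sums such that, for arbitrarily large $U$, the function $S^U/T^U$ is a quotient of two products of powers. Let $\exists\vec yP$ be a summand of $S$, with $\vec y$ not free in $S$ or $T$. After renaming and reordering its existential variables, some summand of $T$ is of the form $\exists\vec yQ$, where $P$ and $Q$ have the same atomic conjuncts, with multiplicities, and
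\[
S\wedge Q\doteq T\wedge P .
\]
\end{lem}

\begin{proof}
Renaming variables which are not free in $S$ or $T$, we may assume that the sets $U$ contain $\vec y$. Write $S^Ub=T^Ua$, where $a$ and $b$ are products of powers. The monomial $\mu_{\vec y}P^Ub$ occurs on the left. It is therefore equal to $\mu_{\vec v}\,Q(\vec v)^Ua$ for some summand of $T$ and some tuple $\vec v$.

Comparing the factors in $\G_0$ shows that $\vec v$ is a permutation of $\vec y$ and that the atomic conjuncts agree. We get $S^UQ(\vec v)^U=T^UP^U$. There are finitely many choices of summand and permutation, so one of them works for arbitrarily large $U$. Lemma~\ref{lemexp} concludes.
\end{proof}

\section{Type isomorphisms}

We isolate the properties needed for completeness, so that one argument gives both the isomorphisms and their axiomatization.

\begin{defi}[Admissible family]
For each $n$, let $\approx_n$ be an equivalence relation on formulas of order at most $n$. This family is \emph{admissible} if:
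\begin{enumerate}
\item[(a)] $\approx_n$ is compatible with $\wedge$, $\vee$, $\forall$ and $\exists$, and $(B\imp A)\approx_n(B'\imp A')$ whenever $B\approx_{n-1}B'$ and $A\approx_nA'$;
\item[(b)] $\approx_n$ contains the upper part of Table~\ref{tablaws};
\item[(c)] $A^g\wedge C\approx_nB^g\wedge C$, with $g\ge1$, implies $A\approx_nB$;
\item[(d)] $A\approx_nB$ implies $A\doteq B$.
\end{enumerate}
\end{defi}

\begin{lem}\label{lemadm}
Isomorphism in $\K_n$ defines an admissible family.
\end{lem}

\begin{proof}
For (a), each connective acts on morphisms by the usual terms. For example, $a:A\vdash M:A'$ gives $f:\forall xA\vdash\Lambda x.M[f\{x\}/a]:\forall xA'$. Together with a plain $(n-1)$-proof $u:B'\vdash N:B$, it also gives
\[
f:B\imp A\vdash\lambda u.M[(f)N/a]:B'\imp A'.
\]
These are plain $n$-proofs, and their values are the expected maps of sets. So inverse pairs are sent to inverse pairs.

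For (b), the usual proofs are plain $n$-proofs whose values are inverse bijections. For currying, this uses the bijection between $T(A\wedge B)$ and $T(A)\times T(B)$. Property (c) is Theorem~\ref{thmcancel}. Property (d) holds because isomorphism in $\K_n$ implies $\cong$.
\end{proof}

\begin{prop}[Completeness]\label{propcomplete}
Let $(\approx_n)$ be admissible, and let $S$ and $T$ be sums of depth at most $\delta$. If $S\doteq T$, then $S\approx_nT$ for all $n\ge\delta$.
\end{prop}

\begin{proof}
We argue by induction on $\delta$, and call this the outer induction.

\emph{Reduction to products.} By Lemma~\ref{lemexp}, $S^U/T^U=1$. Lemma~\ref{lemmatch} gives summands $\exists\vec yP$ of $S$ and $\exists\vec yQ$ of $T$ with $S\wedge Q\doteq T\wedge P$, hence $P\doteq Q$. What remains of $S$ and of $T$ after removing these summands has the same count. In particular, if one remainder is empty so is the other. Iterating, we see that it is enough to treat two products $P\doteq Q$ of depth at most $\delta$.

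By Lemma~\ref{lemshape}, $P$ and $Q$ have the same atomic conjuncts. We remove them and assume that $P$ and $Q$ are conjunctions of blocks. This settles the case $\delta=0$.

\emph{The inner induction.} Two premises $(\vec z,H)$ and $(\vec z\,',H')$ are \emph{equivalent} if $H\doteq H'$ after some bijective renaming of $\vec z\,'$ into $\vec z$. To each class of premises occurring among the conjuncts of $P$ and $Q$, attach the largest depth of the corresponding conclusions. We use an inner induction on the finite multiset of these numbers, with the multiset order. It applies to products with arbitrary free variables. If the multiset is empty, then $P=Q=\top$.

Premises have depth less than $\delta$. By the outer induction and (a), equivalent premises can be made identical. Blocks with the same premise can then be merged, by (b) and Proposition~\ref{propnf}. So we may write
\[
P=\bigwedge_\lambda\forall\vec z_\lambda(H_\lambda\imp S_\lambda),\qquad Q=\bigwedge_\lambda\forall\vec z_\lambda(H_\lambda\imp T_\lambda),
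\]
where $\lambda$ ranges over the classes. The sums $S_\lambda$ and $T_\lambda$ have depth less than $\delta$, and we allow one of them to be $\top$.

\emph{Choice of a minimal premise.} Let $k$ be the least length of the lists $\vec z_\lambda$. Fix fresh variables $\vec z=z_1\dots z_k$ and $v_1,v_2,\dots$, and consider the sets $U=\{z_1,\dots,z_k,v_1,\dots,v_N\}$ for $N\ge1$.

For each such $U$, look at the monomials $H_\lambda(\pi\vec z)^U$, where $\vec z_\lambda$ has length $k$ and $\pi$ is a permutation, and pick one of least degree. Some pair $(\kappa,\pi)$ is picked for infinitely many $U$. We keep only these $U$, and reorder $\vec z_\kappa$ so that $\pi$ is the identity. Write $H$, $S$ and $T$ for $H_\kappa$, $S_\kappa$ and $T_\kappa$. Put
\[
G=\{\pi\mid H(\pi\vec z)\doteq H(\vec z)\},\qquad g=\#G\ge1 .
\]
By Lemma~\ref{lemexp}, after discarding finitely many more $U$, the equality $H_\lambda(\pi\vec z)^U=H(\vec z)^U$ holds exactly when $H_\lambda(\pi\vec z)\doteq H(\vec z)$. This means that $\lambda=\kappa$ and $\pi\in G$.

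\emph{Comparison of the conclusions.} Let $m=\mu_{\vec z}\,H(\vec z)^U$, and let $p$ be a base. We compute the multiplicity of the power $p^m$ in the monomial $P^U$. By \eqref{eqblock} and \eqref{eqpower}, the factor indexed by $\lambda$ and $\vec v$ can contribute only if its exponent $\mu_{\vec v}\,H_\lambda(\vec v)^U$ divides $m$.

In that case $\mu_{\vec v}$ divides $\mu_{\vec z}$, by Lemma~\ref{lemshape}. As $k$ is minimal, $\vec v=\pi\vec z$ for some permutation $\pi$. Then $H_\lambda(\pi\vec z)^U$ divides $H(\vec z)^U$. As the degree of the latter is minimal, the two are equal. So $\lambda=\kappa$, $\pi\in G$, and the exponent is $m$ itself. By \eqref{eqpower}, the multiplicity of $p^m$ in $P^U$ is therefore
\[
\sum_{\pi\in G}\nu_p\big(S(\pi\vec z)^U\big).
\]
The same holds for $Q$ and $T$, and $P^U=Q^U$.

Let $\overline S$ and $\overline T$ be the sums given by Proposition~\ref{propnf} for $\bigwedge_{\pi\in G}S(\pi\vec z)$ and $\bigwedge_{\pi\in G}T(\pi\vec z)$. We have shown that every base has the same multiplicity in $\overline S{}^U$ and in $\overline T{}^U$. So their quotient is a quotient of products of powers.

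Lemma~\ref{lemmatch} now gives products $P_0$ and $Q_0$ with $\overline S\wedge Q_0\doteq\overline T\wedge P_0$. They come from summands of $\overline S$ and $\overline T$, whose existential variables are now fresh free variables. Their atomic conjuncts agree and we delete them, so $P_0$ and $Q_0$ are conjunctions of blocks. All four formulas have depth at most $d$, where $d<\delta$ is the number attached to $\kappa$. The outer induction gives
\begin{equation}\label{eqinner}
\overline S\wedge Q_0\approx_n\overline T\wedge P_0 .
\end{equation}

\emph{Cancellation.} Write $[F]$ for $\forall\vec z(H\imp F)$. By (b), this operation commutes with conjunctions. For $\pi\in G$, the outer induction gives $H(\pi\vec z)\approx_{n-1}H(\vec z)$. Permuting the quantifiers, we get $[S(\pi\vec z)]\approx_n[S]$. Hence $[\overline S]\approx_n[S]^g$, and likewise $[\overline T]\approx_n[T]^g$. So \eqref{eqinner} yields
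\[
[S]^g\wedge[Q_0]\approx_n[T]^g\wedge[P_0].
\]
Write $P=[S]\wedge P'$ and $Q=[T]\wedge Q'$, and put
\[
C=[Q_0]\wedge Q'^{\,g},\qquad C'=[P_0]\wedge P'^{\,g}.
\]
Taking the conjunction of both sides with $P'^{\,g}\wedge Q'^{\,g}$, we obtain
\begin{equation}\label{eqfinal}
P^g\wedge C\approx_nQ^g\wedge C'.
\end{equation}
By (d), and since $P\doteq Q$ and counts are positive, $C\doteq C'$.

A block $\forall\vec x(H'\imp S')$ of $P_0$ or $Q_0$ satisfies
\[
[\forall\vec x(H'\imp S')]\approx_n\forall\vec z\,\forall\vec x\,(H\wedge H'\imp S').
\]
The right-hand side is a block of depth at most $\delta$, and its conclusion has depth less than $d$. After dropping the conjuncts whose conclusion is $\top$, the formulas $C$ and $C'$ thus become conjunctions of blocks of depth at most $\delta$. Compare their multiset with that of $P$ and $Q$. One occurrence of $d$ has disappeared, and the only other changes concern numbers less than $d$. So the inner induction gives $C\approx_nC'$. With \eqref{eqfinal} and (c), we conclude that $P\approx_nQ$.
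\end{proof}

\begin{thm}[Type isomorphisms]\label{thmmain}
For formulas $A$ and $B$ of first-order minimal logic, the following are equivalent:
\begin{enumerate}
\item $A$ and $B$ are isomorphic;
\item $A$ and $B$ have the same count in every finite model;
\item $A$ and $B$ have the same count in every positive finite model;
\item $A=B$ belongs to the least congruence which contains Table~\ref{tablaws} and is closed under the rule
\[
\frac{F^g\wedge C=F'^{\,g}\wedge C}{F=F'}\qquad(g\ge1).
\]
\end{enumerate}
\end{thm}

\begin{proof}
We have seen that (1) implies (2), which implies (3). Also (4) implies (3), since the rule is valid for positive integers.

Assume (3). By Proposition~\ref{propnf}, we may replace $A$ and $B$ by sums. Let $n$ bound their depths. By Lemma~\ref{lemadm} and Proposition~\ref{propcomplete}, they are isomorphic in $\K_n$, which gives (1). The congruence of (4), restricted to each order, is also an admissible family. So Proposition~\ref{propcomplete} gives (4).
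\end{proof}

\begin{cor}[Decidability]
It is decidable whether two formulas of first-order minimal logic are isomorphic.
\end{cor}

\begin{proof}
Search in parallel for two proofs with derivations showing that they are inverse, and for a finite model of the symbols of the two formulas in which the counts differ. By Theorem~\ref{thmmain}, exactly one search succeeds.
\end{proof}

\begin{cor}[Cancellation laws]
Each of $A\wedge C\cong B\wedge C$, $A\vee C\cong B\vee C$ and $(C\imp A)\cong(C\imp B)$ implies $A\cong B$.
\end{cor}

\begin{proof}
The corresponding implications hold for positive integers.
\end{proof}

\section{Extensions and further comments}

The restriction to minimal logic cannot be lifted. Suppose that we add $\bot$ with the $\eta$-rule which makes it an initial object. In a cartesian closed category, every morphism to an initial object is invertible. So $A\cong\bot$ holds exactly when $\neg A$ is provable. This is undecidable, by the negative translation of classical first-order logic.

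\bigskip

The two implications of Theorem~\ref{thmmain} between isomorphism and counting concern different classes of proofs. An arbitrary isomorphism may use function symbols, and may feed results back as arguments. The theorem shows that, between formulas in normal form, it can always be replaced by a stratified one. So Proposition~\ref{propcan} reduces the search for an isomorphism to a finite set of candidates. We have not determined the complexity of the decision problem.

\bigskip

The natural next step is second-order logic, which~\cite{Lau10} proposes for the negative connectives. Stratified proofs make sense there, with instantiation by variables only. What is missing is the easy direction of our theorem. Instantiation by arbitrary formulas has no interpretation in finite models, and we do not know whether second-order isomorphisms with sums preserve counts.

\begin{thebibliography}{ADHS01}

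\bibitem[ADHS01]{ADHS01} T.~Altenkirch, P.~Dybjer, M.~Hofmann and P.~Scott. Normalization by evaluation for typed lambda calculus with coproducts. In \emph{LICS}, 2001.

\bibitem[Ax71]{Ax71} J.~Ax. On Schanuel's conjectures. \emph{Annals of Mathematics}, 93:252--268, 1971.

\bibitem[BDL92]{BDL92} K.~Bruce, R.~Di~Cosmo and G.~Longo. Provable isomorphisms of types. \emph{Mathematical Structures in Computer Science}, 2(2), 1992.

\bibitem[BI19]{BI19} T.~Brock-Nannestad and D.~Ilik. An intuitionistic formula hierarchy based on high-school identities. \emph{Mathematical Logic Quarterly}, 65, 2019. arXiv:1601.04876.

\bibitem[CV93]{CV93} S.~Chaudhuri and M.~Vardi. Optimization of real conjunctive queries. In \emph{PODS}, 1993.

\bibitem[FDB06]{FDB06} M.~Fiore, R.~Di~Cosmo and V.~Balat. Remarks on isomorphisms in typed lambda calculi with empty and sum types. \emph{Annals of Pure and Applied Logic}, 141:35--50, 2006.

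\bibitem[Fri75]{Fri75} H.~Friedman. Equality between functionals. In \emph{Logic Colloquium}, Lecture Notes in Mathematics 453, 1975.

\bibitem[Har10]{Har10} G.~H.~Hardy. \emph{Orders of Infinity}. Cambridge University Press, 1910.

\bibitem[Ili14]{Ili14} D.~Ilik. Axioms and decidability for type isomorphism in the presence of sums. In \emph{CSL-LICS}, 2014. arXiv:1401.2567.

\bibitem[Lau10]{Lau10} O.~Laurent. Game semantics for first-order logic. \emph{Logical Methods in Computer Science}, 6(4:3), 2010.

\bibitem[Lov67]{Lov67} L.~Lov\'asz. Operations with structures. \emph{Acta Mathematica Academiae Scientiarum Hungaricae}, 18:321--328, 1967.

\bibitem[Mac81]{Mac81} A.~Macintyre. The laws of exponentiation. In \emph{Model Theory and Arithmetic}, Lecture Notes in Mathematics 890, 1981.

\bibitem[Pra71]{Pra71} D.~Prawitz. Ideas and results in proof theory. In \emph{Proceedings of the Second Scandinavian Logic Symposium}. North-Holland, 1971.

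\bibitem[Sch17]{Sch17} G.~Scherer. Deciding equivalence with sums and the empty type. In \emph{POPL}, 2017.

\bibitem[Sol83]{Sol83} S.~Soloviev. The category of finite sets and cartesian closed categories. \emph{Journal of Soviet Mathematics}, 22:1387--1400, 1983.

\bibitem[Wil00]{Wil00} A.~J.~Wilkie. On exponentiation: a solution to Tarski's high school algebra problem. \emph{Quaderni di Matematica}, 6:107--129, 2000.

\end{thebibliography}

\appendix

\section{Reasoning by cases}

\begin{lem}[Cases]\label{lemcases}
Let $M$ and $M'$ be proofs of the same formula in a position $w$, and consider an open question of $w$. Suppose that, for each possible answer, $M=M'$ is derivable from Table~\ref{tabeq}, the equations of $w$ and that answer. Then it is derivable from Table~\ref{tabeq} and the equations of $w$.
\end{lem}

\begin{proof}
For an answer $(a)N=b$, $a\{z\}=b$ or $a=\pair bc$, substitute $(a)N$, $a\{z\}$ or the projections of $a$ for the fresh hypotheses throughout the derivation. The answer becomes an identity or an instance of $\eta$.

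Consider the answer $a=[y,b]$. View the derivation as a chain of rewriting steps, and replace each term $L$ of the chain by $\case(a;yb.L)$. The steps which do not use the answer remain valid, since $y$ and $b$ do not occur in $w$. A step which uses it becomes
\[
\case(a;yb.\mathcal C[a])=\case(a;yb.\mathcal C[[y,b]]).
\]
This follows from the $\eta$-rule for the term $\case(c;yb.\mathcal C[c])$ and from $\beta$. So $\case(a;yb.M)=\case(a;yb.M')$. By $\eta$, the two sides are equal to $M$ and $M'$.

For a disjunction, the same argument applied in each branch gives
\[
\case(a;b.M,b.M)=\case(a;b.M',b.M)=\case(a;b.M',b.M'),
\]
and we conclude by $\eta$ again.
\end{proof}

\section{Independence of powers}\label{appwilkie}

We use the following case of Ax's theorem~\cite[Theorem~3]{Ax71}. Let $y_1,\dots,y_j$ be real analytic functions on a connected open subset of $\R^r$, which are linearly independent over $\Q$ modulo the constants. Then the field $\R(y_1,\dots,y_j,e^{y_1},\dots,e^{y_j})$ has transcendence degree over $\R$ at least $j$ plus the rank of the Jacobian matrix of the $y_i$.

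\begin{proof}[Proof of Proposition~\ref{propwilkie}]
Assume that $\G_k$ is independent, and take finitely many of the pairs $(p,m)$ which define the powers of $\G_{k+1}$. Close this set under the powers occurring in bases and exponents. Let $x_1,\dots,x_r$ be the real variables involved.

We can then form a list of functions $y_1,y_2,\dots$, beginning with $\log x_1,\dots,\log x_r$ and containing $m\log p$ for all the chosen pairs, in which each $y_j$ is of one of two kinds:
\begin{enumerate}
\item $y_j=\log p$ for a new non-constant base $p$, and we put $t_j=y_j$;
\item $y_j=m\log p$ for a new pair $(p,m)$, where $p$ is a prime number or $\log p$ comes earlier, and we put $t_j=e^{y_j}$.
\end{enumerate}
In both cases $p$ and $m$ involve only the variables and earlier powers.

We prove by induction on $j\ge r$ that $y_1,\dots,y_j$ are linearly independent over $\Q$ modulo the constants, and that $x_1,\dots,x_r,t_1,\dots,t_j$ are algebraically independent. The first property implies the second. Indeed these $r+j$ functions generate a field containing all the $y_i$ and $e^{y_i}$ for $i\le j$, and the Jacobian has rank $r$. The first property is clear for $j=r$.

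Assume both properties for $j$. Suppose that $\sum_{i\le j+1}q_iy_i$ is constant, where the $q_i$ are integers and $q_{j+1}\ne0$.

If $y_{j+1}$ is of the first kind, then $\prod_i(e^{y_i})^{q_i}$ is constant. The $e^{y_i}$ are distinct non-constant bases and distinct powers. They are thus pairwise non-associate irreducible polynomials over $\Q$ in $x_1,\dots,x_r,t_1,\dots,t_j$. This contradicts unique factorization.

If $y_{j+1}$ is of the second kind, the relation is a polynomial identity over $\R$ in $x_1,\dots,x_r,t_1,\dots,t_j$. Write each $y_i$ as $m_i\log p_i$, with $m_i=1$ for the first kind. When $p_i$ is not constant, $\log p_i$ is one of the indeterminates, and the monomial $m_i\log p_i$ occurs in no other term. Hence $q_i=0$.

In the remaining terms $p_i$ is a prime number and $m_i\ne1$. The coefficient of a given monomial $m$ is $\sum q_i\log p_i$, taken over distinct primes. It vanishes only if all these $q_i$ do. So $q_{j+1}=0$, a contradiction.
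\end{proof}

\end{document}
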